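\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\cala}{\mathcal{A}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\var}{\mathfrak{V}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\sminus}{\smallsetminus}
\numberwithin{equation}{section}

\begin{document}
\title[Point stabilizers of non-split groups]{A non-split sharply $2$-transitive group with a locally finite solvable point stabilizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every group embeds in a sharply $2$-transitive group which has no
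non-trivial abelian normal subgroup and whose point stabilizer is solvable of
derived length $3$. The stabilizer can be chosen free solvable, or locally finite
of exponent $27$. In the opposite direction, a sharply $2$-transitive group with a
virtually abelian point stabilizer always has a non-trivial abelian normal
subgroup. This settles both parts of Mazurov's Problem 12.48 in the Kourovka
Notebook.
\end{abstract}
\maketitle

\section{Introduction}

A sharply $2$-transitive group \emph{splits} if it has a non-trivial abelian
normal subgroup. The finite ones split, by Zassenhaus \cite{Z}. The first
non-split examples are due to Rips, Segev and Tent \cite{RST} (see also
\cite{TZ}), who embedded an arbitrary group in a non-split sharply $2$-transitive
group of characteristic $2$. There are now non-split examples in characteristic
$0$ \cite{RT} and in large prime characteristic \cite{AAT}, as well as simple
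\cite{AT,AG}, linear \cite{GG,AA} and finitely presented \cite{NS} ones, and
examples of large finite exponent \cite{Am}.

On the other hand, the group splits if its point stabilizer is abelian
\cite{KKP,Maz}, is a $2$-group \cite{Su}, or has exponent $3$ or $6$ \cite{May}.
Mazurov \cite[Problem 12.48]{Kou} asked whether it splits when the point stabilizer
\begin{itemize}
\item[(a)] is locally finite, or
\item[(b)] has an abelian subgroup of finite index.
\end{itemize}
Wagner \cite{W} answered (b) positively in characteristic $0$. To our knowledge
no non-split example with a locally finite, or with a solvable, point stabilizer
was known. Appendix \ref{app} gives further background.

We strengthen the embedding theorem of \cite{RST} by making the stabilizer both
locally finite and solvable, so the answer to (a) is no. We also show that the
answer to (b) is yes in every characteristic.

Throughout, $n$ is either $0$ or an odd integer $\ge3$. For a group $H$ put
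$H^{[0]}=H$, and let $H^{[k+1]}$ be generated by the commutators and the $n$-th
powers of elements of $H^{[k]}$. Let $\var_n$ be the variety of groups with
$H^{[3]}=1$. Thus $\var_0$ consists of the solvable groups of derived length at
most $3$. For $n>0$ the groups in $\var_n$ have in addition exponent dividing
$n^3$, so they are locally finite.

An \emph{$n$-series} of a group $A$ is a chain $A_0\ge A_1\ge A_2\ge A_3=1$ of
normal subgroups of $A$ such that $A/A_0$ has no involutions and each
$A_k/A_{k+1}$ is a free $\zz/n\zz$-module. A group with an $n$-series has no
involutions. A subgroup $A\le G$ is \emph{malnormal} if $A\cap A^g=1$ whenever
$g\in G\sminus A$; here $x^g=g^{-1}xg$. For $M\le G$, an \emph{$M$-element} of $G$
is a non-trivial element conjugate to an element of $M$. We call $M$
\emph{separated} in $G$ if any three $M$-elements with product $1$ lie in a single
conjugate of $M$.

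\begin{thm}\label{thm step}
Let $G$ be a group containing an involution. Let $A$ be a malnormal subgroup of
$G$ with an $n$-series $(A_k)$ such that $A_2$ is separated in $G$. Then there are
a group $\hG\ge G$ and a malnormal subgroup $\hA$ of $\hG$ with an $n$-series
$(\hA_k)$ such that
\begin{itemize}
\item[(a)] $\hA\cap G=A$, $\ \hA_k\cap A=A_k$ for all $k$, and $\hA=\hA_0A$;
\item[(b)] $\hA_2$ is separated in $\hG$;
\item[(c)] all ordered pairs of distinct points of $G/A\subseteq\hG/\hA$ lie in
one $\hG$-orbit;
\item[(d)] $|\hG|\le\max(|G|,\aleph_0)$.
\end{itemize}
\end{thm}

\begin{remark}
Choose representatives $g_i$ of the non-trivial double cosets of $A$, closed under
inversion, and write $g_{i^*}=g_i^{-1}$. The group $\hA$ is a quotient of $A*F$,
where $F$ is a free group generated by elements $f_i$, and $\hG$ is obtained from
$G*_A\hA$ by making all the elements $f_ig_if_{i^*}^{-1}$ equal. With $A*F$ in
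place of $\hA$, this is essentially the extension step of \cite{RST}, performed
for all double cosets at once. The difficulty is that a solvable $\hA$ satisfies
short relations such as $[a,b^{f_i}]=1$. Separation is the inductive hypothesis
which prevents these relations from collapsing $\hG$.
\end{remark}

Iterating Theorem \ref{thm step} gives our main result. Parts (1)--(5) are
essentially the main theorem of \cite{RST}; part (6) is new, and needs no further
hypothesis.

\begin{thm}\label{thm main}
Let $A$ be a malnormal subgroup without involutions of a group $G$. Then there are
a group $\calg\ge G$ and a malnormal subgroup $\cala$ of $\calg$ such that
\begin{enumerate}
\item $\cala\cap G=A$;
\item $\calg$ acts sharply $2$-transitively on $\calg/\cala$;
\item $\cala$ has no involutions;
\item $\calg$ does not split;
\item $|\calg|=\max(|G|,\aleph_0)$;
\item $\cala=S\rtimes A$ with $S\in\var_n$. If $A=1$, then $\cala$ is the free
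group of rank $|\calg|$ in $\var_n$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm eg}
Every group embeds in a non-split sharply $2$-transitive group whose point
stabilizer is a free solvable group of derived length $3$. It also embeds in one
whose point stabilizer is locally finite, solvable and of exponent $27$.
\end{thm}
\begin{proof}
Apply Theorem \ref{thm main} with $A=1$, and with $n=0$ or $n=3$.
\end{proof}

The next theorem shows that ``solvable'' cannot be improved to ``virtually
abelian''.

\begin{thm}\label{thm va}
A sharply $2$-transitive group whose point stabilizer has an abelian subgroup of
finite index splits.
\end{thm}

Thus the least derived length of a solvable point stabilizer in a non-split group
is $2$ or $3$. We have not been able to decide which; Remark \ref{rem metab} shows
where the construction fails for metabelian groups. Our stabilizers for $n=3$ are
locally nilpotent, but the question whether a nilpotent stabilizer forces
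splitting \cite[Remark 4.6]{T} remains open. All our examples have characteristic
$2$.

The proof of Theorem \ref{thm step} is a weight test in the style of \cite{Ge},
applied to tracks in the sense of \cite{D}. The proof of Theorem \ref{thm va} is
independent of it. It combines It\^o's commutator calculation \cite{I} with
F\o lner's theorem on difference sets \cite{F}.

\section{Some preliminaries regarding Theorem \ref{thm step}}\label{sect prel}

In \S\S\ref{sect prel}--\ref{sect group} we keep the hypotheses of Theorem
\ref{thm step}, and we put $M=A_2$. Groups act on the left. Let $X=G/A$. By
malnormality, a non-trivial element of $G$ fixes at most one point of $X$. For
$x=gA$ let $M_x=gMg^{-1}$. We shall use separation in the following form.

\begin{lemma}\label{lem sep}
\begin{enumerate}
\item If $m$ is an $M$-element and $mx\ne x$, then $mx\notin M_xm^{-1}x$.
\item There are no distinct $x,y,z\in X$ with $z\in M_xy$ and $z\in M_yx$.
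\end{enumerate}
\end{lemma}
\begin{proof}
(1): Suppose $mx=m'm^{-1}x$ with $m'\in M_x$. Since $M$ has no involutions,
$m^2$ is an $M$-element with the same fixed point as $m$. Hence $m'\ne1$. The
element $m^{-1}m'$ interchanges $x$ and $m^{-1}x$, so its square is trivial:
\[
(m^{-1}m'm)\cdot m^{-2}\cdot m'=1 .
\]
The three factors are $M$-elements, and the last two have different fixed points.
This contradicts separation.

(2): Suppose $z=my=m'x$ with $m\in M_x$ and $m'\in M_y$; both are non-trivial.
Put $g=m'^{-1}m$. Then $gy=x$, so $m'':=g^{-1}mg\in M_y$. From $m=m'g$ we get
$g=(g^{-1}m'^{-1}g)m''$, and therefore
\[
m=(m'g^{-1}m'^{-1}gm'^{-1})\cdot(m'm'').
\]
The first factor is an $M$-element fixing $m'g^{-1}y=m'm^{-1}y$, and the second
lies in $M_y$. As $m$ does not fix $y$, separation forces $m'm''=1$. So $m$ equals
the first factor, and $m'm^{-1}y=x$. Then $my=m'x=m'^2m^{-1}y$, contrary to (1).
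\end{proof}

Let $\Omega$ be the set of $G$-orbits on ordered pairs of distinct points of $X$.
Reversing pairs gives a map $i\mapsto i^*$ of $\Omega$. We choose $g_i\in G$ such
that
\begin{equation}\label{eq gi}
(A,g_iA)\text{ lies in the orbit }i,\qquad\text{and}\qquad g_{i^*}=g_i^{-1}.
\end{equation}
This is possible. If $i\ne i^*$, choose $g_i$ freely for one of the two orbits. If
$i=i^*$, take an element interchanging the two points of a pair $(A,x)$ in $i$; it
is an involution, because its square fixes two points. Since $G$ has an involution
and $A$ has none, there is at least one $i$ with $i=i^*$.

\section{The point stabilizer $\hA$}\label{sect stab}

Here we construct $\hA$ and show that its relations are long in a suitable sense.
Fix $i_0\in\Omega$, put $f_{i_0}=1$, and let $F$ be the free group on letters
$f_i$, $i\in\Omega\sminus\{i_0\}$. Let $E=A*F$, and let $E_0$ be the kernel of the
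map $E\to A/A_0$ which kills $F$. For $k=0,1,2$ let $E_{k+1}$ be the normal
closure in $E$ of $E_k^{[1]}$ and $A_{k+1}$. We set
\[
\hA=E/E_3,\qquad \hA_k=E_k/E_3,\qquad \hM=\hA_2 .
\]

A \emph{reduced word} of length $s\ge1$ is an expression
\begin{equation}\label{eq word}
w=\prod_{r=1}^{s}f_{i_r}a_rf_{j_r}^{-1}\qquad(a_r\in A,\ i_r,j_r\in\Omega)
\end{equation}
in which $j_r\ne i_{r+1}$ for all $r$ modulo $s$, and $a_r\ne1$ whenever
$i_r=j_r$. The $r$-th syllable is a \emph{$k$-fold} if $i_r=j_r$ and $a_r\in A_k$.
There are no $3$-folds. The $2$-folds are called \emph{heavy} and have weight $2$;
all other syllables have weight $1$. The \emph{weight} of $w$ is the sum of the
weights of its syllables.

\begin{thm}\label{thm stab}
\begin{enumerate}
\item $A$ embeds in $\hA$, and $(\hA_k)$ is an $n$-series with $\hA_k\cap A=A_k$
and $\hA=\hA_0A$. The cosets $f_iA$ are distinct in $\hA$.
\item A reduced word whose value in $\hA$ lies in $\hM$ has weight at least $4$.
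\item A reduced word whose value in $\hA$ is $1$ has weight at least $8$.
\end{enumerate}
\end{thm}

Let $\Theta$ be the Bass--Serre tree of $E$ whose vertices are the elements of $E$
and the cosets in $E/A$, with an edge $(w,i)$ from $w$ to $wf_iA$ for each
$w\in E$ and $i\in\Omega$. We call the coset vertices \emph{blocks}. Let
$\Theta_k=E_k\backslash\Theta$.

\begin{lemma}\label{lem ab}
We have $E_k\cap A=A_k$ for all $k$, and for $k\le2$
\[
E_k/E_{k+1}\cong H_1(\Theta_k;\zz/n\zz)\oplus\bigoplus_bA_k/A_{k+1},
\]
where $b$ runs through the blocks of $\Theta_k$.
\end{lemma}
\begin{proof}
Clearly $E_0\cap A=A_0$. Assume $E_k\cap A=A_k$. Then $E_k$ is the fundamental
group of a graph of groups on $\Theta_k$, with a conjugate of $A_k$ at each block
and with all other vertex and edge groups trivial \cite{Se}. The $E$-conjugates of
$A_{k+1}$ are the $E_k$-conjugates of the corresponding subgroups of these vertex
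groups. This gives the formula. The summand at the block $A$ shows that
$E_{k+1}\cap A=A_{k+1}$.
\end{proof}

A reduced word \eqref{eq word} defines a path of length $2s$ in $\Theta$ from $1$
to $w$, passing through the partial products. If $w\in E_k$, its image $p_k(w)$ in
$\Theta_k$ is a closed path. Read cyclically, $p_k(w)$ backtracks only at blocks,
and it backtracks at the $r$-th block exactly when the $r$-th syllable is a
$k$-fold. Conversely, up to translation, every cycle of $\Theta_k$ is $p_k(w)$ for
a reduced word $w\in E_k$ without $k$-folds.

\begin{lemma}\label{lem girth}
Let $k\le2$, and let $w\in E_{k+1}$ be a reduced word of length $s$ without
$(k+1)$-folds. Then either $\Theta_k$ has a cycle with at most $s$ edges, or $w$
has at least four $k$-folds.
\end{lemma}
\begin{proof}
All components of $w$ in the decomposition of Lemma \ref{lem ab} vanish. The first
component is the class of $p_k(w)$, so each edge used by $p_k(w)$ is used at least
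twice. If the image of $p_k(w)$ contains a cycle, that cycle therefore has at most
$s$ edges.

Otherwise the image is a tree. It has at least two leaves, these are blocks, and
each visit to a leaf is a $k$-fold. If a leaf $b$ were visited only once, say at
the $r$-th syllable, the $b$-component of $w$ would be represented by a conjugate
of $a_r$. Then $a_r\in A_{k+1}$, which is excluded. So there are at least four
visits to leaves.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm stab}]
The map $E\to F/F^{[1]}$ which kills $A$ also kills $E_1$, and it sends the $f_i$
to distinct elements. Together with Lemma \ref{lem ab} and $E/E_0\cong A/A_0$ this
gives (1). It also shows that $E_1$ contains no reduced word of length $1$, so
every cycle of $\Theta_1$ has at least $4$ edges. By Lemma \ref{lem girth} with
$k=1$, a reduced word in $E_2$ without $2$-folds has length at least $4$. Hence
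every cycle of $\Theta_2$ has at least $8$ edges.

Now (3) is Lemma \ref{lem girth} with $k=2$. For (2), let $w\in E_2$. If the image
of $p_2(w)$ contains a cycle, then $s\ge4$. Otherwise it has two leaves, and $w$
has two heavy syllables.
\end{proof}

\begin{remark}\label{rem free}
Suppose that $A$ is free in $\var_n$ with basis $Y$, and that $A_k=A^{[k]}$ for
all $k$. By induction $E_k=E^{[k]}$. Hence $\hA$ is free in $\var_n$ with basis
$Y\cup\{f_i:i\ne i_0\}$, and $\hA_k=\hA^{[k]}$.
\end{remark}

\begin{remark}\label{rem metab}
Part (3) has no analogue for a series with two factors. If $\hA$ is metabelian,
$M=[A,A]$, $a\in A\sminus M$, $1\ne m\in M$ and $i\ne j$, then
\[
(f_iaf_i^{-1})(f_jmf_j^{-1})(f_ia^{-1}f_i^{-1})(f_j\,am^{-1}a^{-1}f_j^{-1})=1
\]
is a relation of weight $6$.
\end{remark}

\section{The group $\hG$}\label{sect group}

We now complete the proof of Theorem \ref{thm step}. Put
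\[
\Gamma=G*_A\hA,\qquad \tau_i=f_ig_if_{i^*}^{-1}\quad(i\in\Omega),
\]
so that $\tau_{i^*}=\tau_i^{-1}$. A \emph{relator} is a conjugate in $\Gamma$ of
some $\tau_i\tau_j^{-1}$ with $i\ne j$. Let $N$ be the subgroup generated by the
relators, and let $\hG=\Gamma/N$.

Let $T$ be the Bass--Serre tree of $\Gamma$. It has \emph{black} vertices
$\Gamma/G$, \emph{white} vertices $\Gamma/\hA$ and edges $\Gamma/A$. An element is
\emph{elliptic} if it fixes a vertex. The edges at the black vertex $G$ form the
$G$-set $X$. For $e=\gamma A$ we put $M_e=\gamma M\gamma^{-1}$. A \emph{dart} is an
ordered pair $d=(e,e')$ of distinct edges with a common black vertex. It
\emph{starts} at the white end of $e$, and its reverse is $\bar d=(e',e)$.

\begin{lemma}\label{lem tree}
\begin{enumerate}
\item $\Gamma$ acts freely on the darts, and $\hA$ is malnormal in $\Gamma$.
\item An $\hM$-element of $\Gamma$ fixing the white vertex $\gamma\hA$ lies in
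$\gamma\hM\gamma^{-1}$. One fixing a black vertex $v$ lies in $M_e$ for some edge
$e$ at $v$.
\item $\hM$ is separated in $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The action on darts is free because $A$ is malnormal in $G$. So a non-trivial
element fixes at most one white vertex, and if it fixes a white and a black
vertex, they are adjacent. This gives (1) and, as $\hM\cap A=M$, also (2). Three
elliptic elements with product $1$ have a common fixed vertex \cite[I.6.5]{Se}. So
(3) follows from (2) and the fact that $M$ is separated in $G$.
\end{proof}

The main work is to prove the following.

\begin{thm}\label{thm lift}
\begin{enumerate}
\item $N$ contains no non-trivial elliptic element.
\item Let $x_1\ne1$ be conjugate into $\hA$, let $x_2$ be elliptic, and assume
$x_1x_2\in N$. Then $x_1^{u_1}x_2^{u_2}=1$ for some $u_1,u_2\in N$.
\item Let $x_1,x_2,x_3$ be $\hM$-elements of $\Gamma$ with $x_1x_2x_3\in N$. Then
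$x_1^{u_1}x_2^{u_2}x_3^{u_3}=1$ for some $u_1,u_2,u_3\in N$.
\end{enumerate}
\end{thm}

We first explain how it implies Theorem \ref{thm step}.

\begin{proof}[Proof of Theorem \ref{thm step}]
By Theorem \ref{thm lift}(1), $G$ and $\hA$ embed in $\hG$. All $\tau_i$ have the
same image $t$ in $\hG$. For $i=i^*$ the element $\tau_i$ is a conjugate of the
involution $g_i$, so $t$ is an involution. If some element of $G\sminus A$ lay in
$\hA$, then so would some $g_i$, and hence $t$. But $\hA$ has no involutions. So
$\hA\cap G=A$, and (a) follows from Theorem \ref{thm stab}(1). In $\hG$ the
element $f_i$ maps $(\hA,g_i\hA)$ to $(\hA,t\hA)$, which proves (c). Part (d) is
clear.

Let $a,b\in\hA\sminus\{1\}$ and $\gamma\in\Gamma$ satisfy $a^\gamma b^{-1}\in N$.
By Theorem \ref{thm lift}(2) we have $a^{\gamma u}=b$ for some $u\in N$, and then
$\gamma u\in\hA$ by Lemma \ref{lem tree}(1). Hence $\hA$ is malnormal in $\hG$.
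Finally, by Theorem \ref{thm lift}(3), three $\hM$-elements of $\hG$ with product
$1$ lift to $\hM$-elements of $\Gamma$ with product $1$. So (b) follows from Lemma
\ref{lem tree}(3).
\end{proof}

\subsection*{Axes of relators}
Let $d_i=(A,g_iA)$. Every dart is uniquely of the form $\gamma d_i$. We call $i$
its \emph{type} and $\sigma(\gamma d_i):=\gamma f_i^{-1}$ its \emph{frame}. A dart
$d$ starts at $\sigma(d)\hA$, and there is exactly one dart with a given frame and
a given type. By \eqref{eq gi} we have $\bar d_i=g_id_{i^*}$. Hence
\begin{equation}\label{eq rev}
\text{if $d$ has type $i$, then $\bar d$ has type $i^*$ and }
\sigma(\bar d)=\sigma(d)\tau_i .
\end{equation}

\begin{lemma}\label{lem axis}
A relator $\rho$ translates a line of $T$, its axis, by $4$. Let $d$ and $d'$ be
the darts on the axis which start at a given white vertex and point forwards and
backwards respectively. Let $i$ and $j$ be their types. Then $i\ne j$, the darts
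$d$ and $d'$ have the same frame $\gamma$, and
$\rho=\gamma\tau_i\tau_j^{-1}\gamma^{-1}$. The forward darts along the axis have
types $i$ and $j^*$ alternately.
\end{lemma}
\begin{proof}
Let $\rho=\tau_i\tau_j^{-1}=\tau_i\tau_{j^*}$. Follow the dart of frame $1$ and
type $i$, then the dart of frame $\tau_i$ and type $j^*$, and continue with the
translates of these two darts under the powers of $\rho$. By \eqref{eq rev} this
is a path. At each white vertex on it, the forward and the backward dart have the
same frame and different types. Their first edges are then distinct, by Theorem
\ref{thm stab}(1). So the path is the axis of $\rho$. The formula for $\rho$ holds
at the frames $1$ and $\tau_i$, and the general case follows by translation.
\end{proof}

\subsection*{Pictures}
Let $x_1,\dots,x_k$ be elliptic elements with product in $N$. Let $P$ be an
oriented sphere with $k$ \emph{holes} and a base point on $\partial P$. Fix
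standard loops $c_1,\dots,c_k$ with $c_1\cdots c_k=1$ in $\pi_1(P)$, where $c_l$
runs along a path $q_l$, around the $l$-th hole, and back. A \emph{filling} of
size $r$ consists of $r$ disjoint closed \emph{discs} in the interior of $P$ and a
homomorphism $\psi\colon\pi_1(\Sigma)\to\Gamma$, where $\Sigma$ is $P$ without the
interiors of the discs, such that
\begin{itemize}
\item the boundary of each disc is mapped to a relator;
\item after $q_l$ is pushed off the discs, $\psi(c_l)=x_l^{u_l}$ for some
$u_l\in N$.
\end{itemize}
The second condition does not depend on how $q_l$ is pushed off the discs.
Fillings exist because $x_1\cdots x_k$ is a product of relators. A filling of size
$0$ gives $x_1^{u_1}\cdots x_k^{u_k}=1$. The \emph{holonomy} of a closed curve in
$\Sigma$ is its image under $\psi$, defined up to conjugacy and inversion.

Take a filling of least size $r$, and assume $r>0$. Choose a $\psi$-equivariant
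map from the universal cover of $\Sigma$ to $T$ as follows. Each boundary line
over a disc is mapped homeomorphically onto the axis of its relator, and each
boundary line over a hole is mapped to a vertex. The map is then extended over a
triangulation, transversely to the midpoints of the edges of $T$. The preimage of
the midpoints descends to a compact $1$-manifold in $\Sigma$, with four endpoints
on each disc and none on the holes. Its components with endpoints are called
\emph{arcs}. The endpoints cut the boundary of each disc into four \emph{corners},
alternately black and white. The \emph{type} of a black corner is the type of the
forward dart of the axis there. By Lemma \ref{lem axis},
\begin{equation}\label{eq corners}
\text{the two black corners of a disc have types $i$ and $l$ with $l\ne i^*$.}
\end{equation}

The discs and arcs form a $4$-regular graph on the sphere. Let $\Pi$ be one
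connected component of it. Each face of $\Pi$ is an open disc in the sphere; it
may contain holes and other components. The simple closed curve running just
inside the boundary of a face misses the $1$-manifold. So a lift of this curve is
mapped close to a single vertex $v$ of $T$, and its holonomy $h$ fixes $v$. We
call $h$ the holonomy of the face, and we give the face the colour of $v$. Every
arc of $\Pi$ has a black face on one side and a white face on the other.

A lifted arc is mapped to the midpoint of an edge $e$. The axes at its two ends
contain darts $(e,e')$ and $(e,e'')$. We call the arc \emph{degenerate} if
$e'=e''$, \emph{heavy} if $e'\ne e''\in M_ee'$, and \emph{light} otherwise. Its
\emph{weight} $\theta$ is $0$, $2$ or $1$ respectively. Consider a face with $s$
arcs on its boundary.

If the face is black, then along the lifted boundary we read a sequence
$(e_p)_{p\in\zz}$ of edges at $v$ such that
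\begin{equation}\label{eq black}
\begin{gathered}
e_{p+1}\ne e_p,\qquad e_{p+s}=he_p,\\
\text{and the $p$-th arc has the darts }(e_p,e_{p-1}),\ (e_p,e_{p+1}).
\end{gathered}
\end{equation}

If the face is white, then by Lemma \ref{lem axis} the two darts at the corner
following the $p$-th arc have a common frame $\gamma_p$ and different types. So
the $p$-th arc has a dart of frame $\gamma_{p-1}$ and type $i_p$, and a dart of
frame $\gamma_p$ and type $j_p$, where $j_p\ne i_{p+1}$. These two darts have the
same first edge, so $\gamma_{p-1}f_{i_p}a_p=\gamma_pf_{j_p}$ for some $a_p\in A$.
As $\gamma_s=h\gamma_0$, we obtain
\begin{equation}\label{eq white}
\gamma_0^{-1}h\gamma_0=\prod_{p=1}^sf_{i_p}a_pf_{j_p}^{-1}.
\end{equation}
The two darts of the $p$-th arc are the translates of $d_{i_p}$ and $a_pd_{j_p}$
by $\gamma_{p-1}f_{i_p}$. Hence this arc is degenerate exactly when $i_p=j_p$ and
$a_p=1$, and it is heavy exactly when $i_p=j_p$ and $1\ne a_p\in M$.

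\begin{lemma}\label{lem deg}
A degenerate arc $\alpha$ of $\Pi$ joins the two ends of one black corner of a
disc $D$, and the type $i$ of this corner satisfies $i=i^*$. The arc and the
corner bound a black face whose holonomy is an involution. If the other black
corner of $D$ has type $l$, then the two boundary curves of a regular
neighbourhood of $D\cup\alpha$ have holonomies $\tau_i$ and $\tau_l$.
\end{lemma}
\begin{proof}
The axes at the two ends of a lift of $\alpha$ contain a common dart $d$, of type
$i$ and frame $\gamma$, say. Since $\Sigma$ is oriented, they traverse $d$ in
opposite directions. By Lemma \ref{lem axis} their relators have the form
$\gamma\tau_j\tau_i^{-1}\gamma^{-1}$ and $\gamma\tau_i\tau_{j'}^{-1}\gamma^{-1}$.
Their product, in either order, is a relator or is trivial. If $\alpha$ joined two
different discs, we could replace them by a regular neighbourhood of their union
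with $\alpha$, and discard this new disc if its holonomy is trivial. This would
give a smaller filling.

So both ends of $\alpha$ lie on one disc $D$. The black corners next to these ends
have types $i$ and $i^*$. By \eqref{eq corners} they are the same corner, and
$i=i^*$. Thus $\alpha$ and this corner bound a black face with $s=1$. By
\eqref{eq black} its holonomy $h$ reverses $d$, so $h=\gamma\tau_i\gamma^{-1}$ by
\eqref{eq rev}, and this is an involution. The relator for which $d$ is a forward
dart is $\rho=\gamma\tau_i\tau_l\gamma^{-1}$. The second boundary curve therefore
has holonomy $h\rho=\gamma\tau_l\gamma^{-1}$.
\end{proof}

We say that $\Pi$ is \emph{reduced} if, in the notation of Lemma \ref{lem deg},
$l\ne l^*$ for every degenerate arc. Define the \emph{curvature} of a face by
\[
\kappa=8-\sum\theta\quad\text{(white faces)},\qquad
\kappa=8-\sum(4-\theta)\quad\text{(black faces)},
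\]
the sums being taken over the arcs of its boundary. If $\Pi$ has $V$ discs, then
it has $2V$ arcs and $V+2$ faces. Hence
\begin{equation}\label{eq GB}
\sum\kappa=8(V+2)-4\cdot2V=16 .
\end{equation}

\begin{prop}\label{prop curv}
Assume that $\Pi$ is reduced, and consider a face with holonomy $h$. Then
$\kappa<8$. If $h=1$, then $\kappa\le0$. If $h$ is an $\hM$-element, then
$\kappa\le5$.
\end{prop}
\begin{proof}
\textbf{Case 1.} The face is white.

Suppose that its $p$-th arc is degenerate, and let $D$ and $l$ be as in Lemma
\ref{lem deg}. The corners before and after this arc are the two white corners of
$D$, so $\{j_{p-1},i_{p+1}\}=\{l,l^*\}$, and these two types are distinct. The
neighbouring arcs have an end at the black corner of type $l\ne l^*$, so they are
not degenerate. Hence, after the trivial syllables are deleted, \eqref{eq white}
is a non-empty reduced word, and its weight is $\sum\theta$. This gives
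$\kappa<8$. If $h=1$, then $\kappa\le0$ by Theorem \ref{thm stab}(3). If $h$ is an
$\hM$-element, then $\gamma_0^{-1}h\gamma_0\in\hM$ by Lemma \ref{lem tree}(2), and
$\kappa\le4$ by Theorem \ref{thm stab}(2).

\textbf{Case 2.} The face is black.

Each arc contributes at least $2$ to $\sum(4-\theta)$, so $\kappa<8$. In the other
two assertions $h$ is not an involution, so the face has no degenerate arc. We use
\eqref{eq black}, and we identify the edges at $v$ with $X$.

Let $h=1$. Then $s\ne1$, and $s\ne2$ because there is no degenerate arc. If
$s\ge4$, then $\kappa\le8-2s\le0$. If $s=3$, then at most one arc is heavy by
Lemma \ref{lem sep}(2), so $\kappa\le8-(2+3+3)=0$.

Let $h$ be an $\hM$-element. If $s\ge2$, then $\kappa\le4$. If $s=1$, the only arc
has the darts $(e_0,h^{-1}e_0)$ and $(e_0,he_0)$. It is light, by Lemmas
\ref{lem tree}(2) and \ref{lem sep}(1), so $\kappa=5$.
\end{proof}

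\begin{proof}[Proof of Theorem \ref{thm lift}]
(1): Suppose the assertion is false. Among all non-trivial elliptic $x_1\in N$ and
all their fillings (with $k=1$), choose one of least size $r$. Then $r>0$. By
minimality, a simple closed curve with elliptic holonomy has trivial holonomy if
one of its sides contains no hole and fewer than $r$ discs.

If $\Pi$ were not reduced, both boundary curves in Lemma \ref{lem deg} would have
an involution as holonomy, for some degenerate arc. One of them cuts off a side
containing neither $D$ nor the hole, which is impossible. So $\Pi$ is reduced.
Moreover, every face not containing the hole has trivial holonomy. Proposition
\ref{prop curv} gives $\sum\kappa<8$, contrary to \eqref{eq GB}.

(2) and (3): Take a filling of least size, with $k=2$ or $k=3$ respectively, and
suppose that its size is positive. Every simple closed curve in $\Sigma$ has at
most one hole on one of its sides. So the image of its holonomy in $\hG$ is
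conjugate into the image of $\hA$. By (1), this image of $\hA$ has no involutions,
whereas involutions of $\Gamma$ remain involutions in $\hG$. Thus no face has an
involution as holonomy, and $\Pi$ has no degenerate arcs. In particular $\Pi$ is
reduced.

The holonomy of a face containing no hole is elliptic and lies in $N$, so it is
trivial by (1). If at most two faces contain holes, then $\sum\kappa<16$ by
Proposition \ref{prop curv}, contrary to \eqref{eq GB}. This proves (2).

In (3) it remains to consider the case in which three faces contain one hole each.
The holonomy $h$ of the face containing the $l$-th hole is elliptic, and modulo
$N$ it is conjugate to $x_l^{\pm1}$. By (2), $h$ is conjugate to $x_l^{\pm1}$ in
$\Gamma$, so it is an $\hM$-element. Now Proposition \ref{prop curv} gives
$\sum\kappa\le15$, again contrary to \eqref{eq GB}.
\end{proof}

\section{The proof of Theorem \ref{thm main}}

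Let $G^{(0)}=G*C_2*C_2$ and $A^{(0)}=A$. A free factor is malnormal, so $A^{(0)}$
is malnormal in $G^{(0)}$. Give $A^{(0)}$ the $n$-series all of whose terms are
trivial; the trivial subgroup is separated. Applying Theorem \ref{thm step}
repeatedly, we obtain groups $G^{(s)}$ with malnormal subgroups $A^{(s)}$ and
$n$-series $(A^{(s)}_k)$, for $s=0,1,2,\dots$. Put
\[
\calg=\bigcup_sG^{(s)},\qquad\cala=\bigcup_sA^{(s)},\qquad
S=\bigcup_sA_0^{(s)} .
\]
By Theorem \ref{thm step}(a) we have $\cala\cap G^{(s)}=A^{(s)}$ for all $s$. This
gives (1), and it shows that $\cala$ is malnormal in $\calg$. Any two ordered
pairs of distinct points of $\calg/\cala$ lie in some $G^{(s)}/A^{(s)}$, so they
are in one $G^{(s+1)}$-orbit. Together with malnormality this proves (2). Parts
(3) and (5) are immediate.

Suppose that $K\ne1$ is an abelian normal subgroup of $\calg$. Then $K$ is regular
on $\calg/\cala$, so $\calg/K\cong\cala$ has no involutions. Hence all involutions
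of $\calg$ lie in $K$, and they commute. This is false in $C_2*C_2$, which proves
(4).

By Theorem \ref{thm step}(a), $S$ is normal in $\cala$, $S\cap A=1$ and
$\cala=SA$. Each $A_0^{(s)}$ lies in $\var_n$, hence so does $S$. If $A=1$, then
by Remark \ref{rem free} the $A^{(s)}$ are free in $\var_n$ on an increasing chain
of bases. The first step already adds $|G^{(0)}|=|\calg|$ basis elements. This
proves (6).\qed

\section{The proof of Theorem \ref{thm va}}

In this section $G$ is sharply $2$-transitive on a set $X$, and $B$ is an abelian
subgroup of finite index in the stabilizer $A$ of a point $o$. By \cite{Z} we may
assume that $X$ is infinite. The hypotheses on $(G,A,B)$, with the index fixed,
are first-order. So is splitting, which says that some $z\ne1$ commutes with all
its conjugates. Passing to an elementary extension, we may therefore assume that
\[
|A|>\cont:=2^{\aleph_0}.
\]

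A subgroup is \emph{semiregular} if its non-trivial elements have no fixed points.
If $h\ne1$ fixes a point, then this point is unique, and everything commuting with
$h$ fixes it. Hence
\begin{equation}\label{eq cent}
\text{the centralizer of a fixed-point-free element is semiregular.}
\end{equation}

Fix a point $w\ne o$ and a conjugate $E$ of $B$ contained in the stabilizer $G_w$.
Let $\mu$ be a translation invariant, finitely additive probability measure on all
subsets of the abelian group $E$. The words ``null'' and ``almost all'' refer to
$\mu$. Our aim is the following.

\begin{prop}\label{prop H}
There is a non-trivial semiregular subgroup $H$ of $G$ which is normalized by a
subgroup $E_2$ of finite index in $E$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm va}, given Proposition \ref{prop H}]
Let $L=Hw$. This set is invariant under $E_2$ and is different from $\{w\}$, so it
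is infinite. Since $H$ is transitive on $L$, the $G$-translates of $L$ containing
$w$ form one $G_w$-orbit, and this orbit is finite. So each point lies in finitely
many translates of $L$. By $2$-transitivity, any two distinct points lie in the
same number $\lambda$ of translates.

Suppose $y\notin L$. There are distinct $x,x'\in L$ which lie in exactly the same
translates through $y$. Then $x$ and $x'$ lie in the $\lambda$ translates through
$x$ and $y$, and also in $L$, a contradiction. Thus $L=X$, and $HE_2$ has finite
index in $G=HG_w$.

Let $K\ne1$ be the normal core of $HE_2$. As $E_2$ is abelian, $[K,K]\le H$. If
$[K,K]=1$, then $G$ splits. Otherwise $[K,K]$ is a non-trivial normal subgroup of
a $2$-transitive group, so it is transitive, and hence regular. A regular normal
subgroup of a sharply $2$-transitive group is abelian \cite{N}, so again $G$
splits.
\end{proof}

The first lemma is the calculation of It\^o \cite{I}.

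\begin{lemma}\label{lem ito}
Let $C$ be an abelian subgroup of $G$ and let $a\in B$. Then the elements
$a(a^q)^{-1}$, with $q\in C$ and $qa\in BC$, commute with each other.
\end{lemma}
\begin{proof}
Write $\{x,y\}=x(x^y)^{-1}$. Then $\{x,by\}=\{x,y\}$ for $x,b\in B$, and
$\{xc,y\}=\{x,y\}$ for $y,c\in C$. Let $q,q'\in C$ satisfy $qa=bc$ and $q'a=b'c'$,
where $b,b'\in B$ and $c,c'\in C$. Then
\[
\{a,q\}^{aq'^{-1}}=\{a,c\}^{q'^{-1}}=\{b',c\},\qquad
\{a,q\}^{q'^{-1}a}=\{b',q\}^{a}=\{b',c\}.
\]
Hence $\{a,q\}$ commutes with $aq'^{-1}a^{-1}q'=\{a,q'\}$.
\end{proof}

\begin{lemma}\label{lem z}
There are a fixed-point-free $z\in G$ and a set $U\subseteq E$ with $\mu(U)>0$
such that $z$ commutes with $z^e$ for all $e\in UU^{-1}$.
\end{lemma}
\begin{proof}
Since $A$ has two double cosets in $G$, the number $m$ of double cosets of $B$ is
finite. Choose $m+1$ elements of $G$ in distinct left cosets of $B$. For each
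$e\in E$, left multiplication by $e$ moves two of them into a common double coset.
So there are two of them, $g$ and $g'$, and a double coset $D$, such that
\[
V=\{e\in E:\ eg,\,eg'\in D\}
\]
has positive measure. Multiplying $g$ and $g'$ on the left by an element of $V$,
we may assume that $1\in V$. Then $D=BgB$, and $g'B=agB$ for some $1\ne a\in B$.

Put $C=gBg^{-1}$. For $e\in V$ both $e$ and $ea$ lie in $BC$. Writing $e=bq$ with
$b\in B$ and $q\in C$, we get $a^e=a^q$ and $qa\in BC$. By Lemma \ref{lem ito},
the elements $\delta(e)=a(a^e)^{-1}$, $e\in V$, commute with each other.

As $E$ is infinite, there is $1\ne\varepsilon\in E$ such that
$U=V\cap\varepsilon^{-1}V$ has positive measure. Let $z=\delta(\varepsilon)$. For
$e\in U$ we have $z^e=\delta(e)^{-1}\delta(\varepsilon e)$. So the $z^e$,
$e\in U$, commute with each other, which is the required property.

The element $z=a\varepsilon^{-1}a^{-1}\varepsilon$ does not fix $w$, because
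$a^{-1}w\ne w$ and $\varepsilon$ fixes only $w$. In particular $z\ne1$. If $z$
fixed a point $v\ne w$, then for distinct $e,e'\in U$ the commuting elements $z^e$
and $z^{e'}$ would have different fixed points, which is impossible.
\end{proof}

For a homomorphism $\chi$ from $E$ to a finite-dimensional torus, and for
$\eta>0$, let $W_\eta=\{e\in E:\|\chi(e)\|<\eta\}$, where $\|\cdot\|$ is the
distance to the identity. Finitely many translates of $W_\eta$ cover $E$, so
$\mu(W_\eta)>0$. The next lemma is F\o lner's theorem \cite{F}; we recall the
argument.

\begin{lemma}\label{lem folner}
There are $\chi$ and $\eta_0>0$ such that $W_{\eta_0}\sminus UU^{-1}$ is null.
\end{lemma}
\begin{proof}
The function $\varphi(e)=\mu(U\cap eU)$ is positive definite, so it is the Fourier
transform of a finite positive measure $\nu$ on the dual of $E$. Write
$\varphi=\varphi_a+\varphi_c$ according to the atomic and continuous parts of
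$\nu$. By the mean ergodic theorem, $\nu$ has an atom of mass at least $\mu(U)^2$
at the trivial character, so $\varphi_a(1)>0$. By Wiener's lemma,
$\int|\varphi_c|^2d\mu=0$. Since $\varphi_a$ is a uniform limit of linear
combinations of characters, we have $|\varphi_a|>\varphi_a(1)/2$ on some
$W_{\eta_0}$. On $W_{\eta_0}\sminus UU^{-1}$ the function $\varphi$ vanishes, so
there $|\varphi_c|>\varphi_a(1)/2$. This can happen only on a null set.
\end{proof}

Fix this $\chi$, and let $E_1=\ker\chi$. Then $[G_w:E_1]\le\cont<|E_1|$. Let
$\cals$ be the set of non-trivial semiregular subgroups of $G$ which are
normalized by $E_1$.

\begin{lemma}\label{lem meet}
The relation $D_1\cap D_2\ne1$ is an equivalence relation on $\cals$, and each of
its classes is closed under finite intersections.
\end{lemma}
\begin{proof}
Let $D\in\cals$. The map $h\mapsto hw$ embeds $D$, with the conjugation action of
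$E_1$, into the $E_1$-set $X$. Hence $E_1$ acts freely on $D\sminus\{1\}$ and has
at most $\cont$ orbits on $D$. In particular $|D|>\cont$.

We claim that any $D_1,D_2\in\cals$ contained in $D$ meet non-trivially. Take
$1\ne h\in D_1$. The coset $hD_2$ has more than $\cont$ elements, so
$(hd)^\varepsilon=hd'$ for some $d,d'\in D_2$ and $1\ne\varepsilon\in E_1$. Then
\[
1\ne h^{-1}h^\varepsilon=d'(d^\varepsilon)^{-1}\in D_1\cap D_2,
\]
as claimed.

If now $D_1,D_2\in\cals$ both meet $D$ non-trivially, the claim applies to
$D_1\cap D$ and $D_2\cap D$. This proves transitivity. A non-trivial intersection
$D_1\cap D_2$ lies in $\cals$ and is equivalent to $D_1$, which proves the last
assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop H}]
Let $Z$ be the set of all $h\in G$ for which there is $\eta>0$ such that $h$
commutes with $z^e$ for almost all $e\in W_\eta$. This is a subgroup. It is
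semiregular by \eqref{eq cent}, and it is normalized by $E_1$. By Lemmas
\ref{lem z} and \ref{lem folner}, $z^e\in Z$ for every $e\in W_{\eta_0}$. In
particular $z\in Z$, so $Z\in\cals$, and $z^e\in Z\cap Z^e$ for $e\in W_{\eta_0}$.

The group $E$ permutes the equivalence classes of Lemma \ref{lem meet}. Let $E_2$
be the stabilizer of the class of $Z$. It contains $W_{\eta_0}$, so it has finite
index in $E$. Put $H=\langle z^e:e\in E_2\rangle$.

Let $e_1,\dots,e_m\in E_2$. By Lemma \ref{lem meet} there is an element
$1\ne h\in Z^{e_1}\cap\dots\cap Z^{e_m}$, and it is fixed-point-free. For $\eta$
small enough and almost all $e\in W_\eta$, the element $h$ commutes with all of
$z^{ee_1},\dots,z^{ee_m}$. So a conjugate of $h$ centralizes
$\langle z^{e_1},\dots,z^{e_m}\rangle$, and this subgroup is semiregular by
\eqref{eq cent}. Hence $H$ is semiregular. It is non-trivial and is normalized by
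$E_2$.
\end{proof}

\appendix

\section{Some background and a near-domain point of view}\label{app}

A permutation group is \emph{sharply $2$-transitive} if it acts regularly on the
ordered pairs of distinct points. Its involutions are all conjugate. If they have
no fixed points, the group has \emph{characteristic $2$}. Otherwise the products
of two distinct involutions all have the same order. The characteristic is then
$0$ if this order is infinite, and is the order itself, an odd prime, if it is
finite. Groups of characteristic $3$ split \cite{K}. We refer to \cite{T} for a
recent survey.

Mayr \cite{May} asked whether a sharply $2$-transitive group is finite when its
point stabilizer has finite exponent. Sysak \cite[Problem 10.64]{Kou} asked for a
non-periodic $2$-transitive group with a periodic point stabilizer. Amelio
\cite{Am} settled both questions with non-split groups whose stabilizers have very
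large exponent, using iterated small cancellation. The groups of Theorem
\ref{thm main} contain $C_2*C_2$, so for $A=1$ and $n=3$ they are examples for
both questions with a stabilizer of exponent $27$.

The sharply $2$-transitive groups are exactly the affine groups of
\emph{near-domains}. The point stabilizer is the multiplicative group of the
near-domain, and the group splits if and only if the near-domain is a
\emph{near-field} \cite{K}. In this language, Theorems \ref{thm main} and
\ref{thm va} give the following.

\begin{thm}
Let $n$ be $0$ or an odd integer $\ge3$. Every free group of infinite rank in
$\var_n$ is the multiplicative group of a near-domain of characteristic $2$ which
is not a near-field. Every near-domain whose multiplicative group is virtually
abelian is a near-field.
\end{thm}

\end{document}
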